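\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zig}{\addtocounter{Lem}{1}\tag{\theLem}}

\begin{document}

\title[Effective descent from the Morava module]{Every $K(n)$-local spectrum
splits off an explicit finite stage of the homotopy fixed points of its
Morava module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Davis and Torii showed that $L_{K(n)}(X)\simeq(L_{K(n)}(E_n\wedge X))^{hG_n}$
for every spectrum $X$. The right side is a totalization. At every height and
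prime, we give an explicit partial totalization of which $L_{K(n)}(X)$ is a
natural retract, and hence an explicit horizontal vanishing line in the
descent spectral sequence of every $X$. When $p-1$ divides $n$, we show that
the number of stages needed is $p^{n/(p-1)}$, up to a factor
$O(n^2\log(2n))$. We also obtain vanishing lines for all finite $p$-subgroups
at odd primes. At $p=2$, our lower bound disproves, at every odd height
$n\geq5$, the conjecture of Duan, Li and Shi on the strong vanishing line of
the $K(n)$-local sphere.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Davis and Torii \cite{DT} recovers every $K(n)$-local spectrum
from its Morava module by means of an infinite homotopy limit. This note
determines, up to a factor that is polynomial in $n$, how much of that limit
is needed.

To be precise, fix a prime $p$ and a height $n\geq1$. Write $E_n$ for the
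Lubin--Tate spectrum of the Honda formal group over $\F=\F_{p^n}$, so that
\[\pi_*E_n=W(\F)[[u_1,\dots,u_{n-1}]][u^{\pm1}],\qquad |u|=-2,\]
and write $G_n=S_n\rtimes\mathrm{Gal}(\F/\F_p)$ for the extended Morava
stabilizer group. Building on the work of Devinatz and Hopkins \cite{DH},
Davis and Torii prove that
\begin{equation}\label{dt}\zig
L_{K(n)}(X)\simeq(L_{K(n)}(E_n\wedge X))^{hG_n}
\end{equation}
for all spectra $X$. The right side is the totalization of a cosimplicial
spectrum of continuous cochains. Their proof identifies this cosimplicial
spectrum with $L_{K(n)}(E_n^{\wedge(\bullet+1)}\wedge X)$, so that the descent
spectral sequence is the $K(n)$-local $E_n$-Adams spectral sequence.

Let $\Tot_s(X)$ be the $s$th partial totalization, which uses only cochains
of degree at most $s$. Define $e(n,p)$ to be the least $N$ for which
\[L_{K(n)}(X)\longrightarrow\Tot_{N-1}(X)\]
has a left inverse that is natural in $X$. Following \cite{DLS}, we say that
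a spectral sequence has a \emph{strong vanishing line at $N$} if
$E_{N+1}=E_\infty$ and $E_{N+1}^{s,*}=0$ for $s\geq N$. The descent spectral
sequence of every $X$ has such a line at $e(n,p)$.

The finiteness of $e(n,p)$ follows from the work of Hopkins and Ravenel
\cite{Rav92}; see \cite[Proposition 10.10]{MGal}. It underlies the
categorical forms of (\ref{dt}) due to Mathew \cite{MGal} and Mor \cite{Mor}.
However, the argument uses the thick subcategory theorem and gives no bound.
Explicit vanishing lines for $G_n$ have been found in special cases. If
$(p-1)\nmid n$, there is one at $n^2+1$, because the cohomological dimension
is finite (see \cite{Henn}). If $n=p-1\geq2$, there is one at $3n^2+1$ for
$X=S^0$ \cite{GHMR,BLLLSZ}. For \emph{finite} subgroups at $p=2$, Duan, Li and
Shi \cite{DLS} gave strong vanishing lines at all heights. In
\cite[Section 1.3]{DLS} they ask for the analogue at odd primes. They also
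conjecture that the descent spectral sequence of $L_{K(n)}(S^0)$ at $p=2$ has
a strong vanishing line at $n^2$ plus the largest of their bounds for finite
subgroups. For odd $n$, this number is $n^2+2^{n+1}-1$.

Our bounds involve the following constants. If $(p-1)\nmid n$, set $m=0$.
Otherwise write $n=(p-1)k$, let $p^{m-1}$ be the largest power of $p$ dividing
$k$, and set
\[q=p^k,\qquad
c=\begin{cases}2p(q-1)&p\text{ odd},\\ 2(q-1)&p=2,\end{cases}\qquad
N_j=\Bigl(\frac{n^2}{p^{j-1}(p-1)}+1\Bigr)(p^{j-1}c+1).\]
Let $N'=(n^2/4+1)(4c+1)$ if $p=2$ and $n\equiv2\pmod 4$, and let $N'=0$ in all
other cases.

\begin{Thm}\label{main}
Let $N=N(n,p)=n^2+1+N_1+\dots+N_m+2N'$. For every spectrum $X$, the map
$L_{K(n)}(X)\to\Tot_{N-1}(X)$ has a natural left inverse, and the descent
spectral sequence for $\pi_*((L_{K(n)}(E_n\wedge X))^{hG_n})$ has a strong
vanishing line at $N$. If $(p-1)\mid n$, then
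\[N(n,p)\leq3(m+2)\,n(n+1)\,p^{n/(p-1)}.\]
\end{Thm}

Theorem \ref{main} is proved in Section \ref{secmain} by reduction to finite
subgroups. These are treated by the next result, whose proof is in Section
\ref{secfinite}.

\begin{Thm}\label{finite}
Let $F\subset S_n$ be a nontrivial finite $p$-group. Then $E_n^{hF}$ is a
retract of a spectrum having a filtration with at most $c|F|/p+1$ layers, each
a finite sum of suspensions of $E_n$. In particular, for odd $p$ the homotopy
fixed point spectral sequence of $E_n^{hF}$ has a strong vanishing line at
$2|F|(p^{n/(p-1)}-1)+1$.
\end{Thm}

For $p=2$ this is the bound of \cite{DLS}. For odd $p$ it supplies an upper
bound for their question at all heights. The last theorem, proved in Section
\ref{seclower}, shows that the exponential term in Theorem \ref{main} cannot
be improved, even for the sphere.

\begin{Thm}\label{lower}
Suppose that $(p-1)\mid n$ and $(n,p)\neq(1,2)$. Let
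\[r=\begin{cases}2q-1-\sum_{i=1}^{k-1}(2p^i-1)&p\text{ odd},\\
3\cdot2^n-3&p=2.\end{cases}\]
In the descent spectral sequence of $L_{K(n)}(S^0)$, the group $E_r^{s,0}$ is
nonzero for infinitely many $s$. Hence there is a nonzero differential of
length at least $r$, and there is no strong vanishing line at any $N<r$.
\end{Thm}

We have $r>q$, and $3\cdot2^n-3>n^2+2^{n+1}-1$ for $n\geq5$. This gives the
following consequence.

\begin{Cor}
If $(p-1)\mid n$ and $(n,p)\neq(1,2)$, then
\[p^{n/(p-1)}<e(n,p)\leq3(m+2)\,n(n+1)\,p^{n/(p-1)}.\]
The conjecture of Duan, Li and Shi for $G_n$ is false at every odd height
$n\geq5$.
\end{Cor}

We do not determine $e(n,p)$ exactly, and we do not know whether the
polynomial factor is needed. Our bounds are not optimal at $n=p-1$, where the
results cited above are better for the sphere. Also, what we disprove is the
collapse asserted by the conjecture; we do not locate the vanishing line of the
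$E_\infty$-page alone.

Several ideas below come from earlier work. Bounding the length of a
differential by combining connectivity with a vanishing statement in geometric
fixed points is a method of Hill, Hopkins and Ravenel \cite{HHR}. Passing from
a central subgroup to a finite group by a norm is the method of \cite{DLS}.
The first step of our reduction to normalizers is the one used by Henn
\cite{Henn} at height $p-1$. The valuation of $\zeta_p-1$, which is the source
of the number $q$, plays a similar role in Carrick's work on chromatic defect
\cite{Car}. Hill, Hopkins and Ravenel have also announced a calculation of the
$C_p$-homotopy fixed point spectral sequence at height $(p-1)k$. To our
knowledge it is unpublished, and we do not use it.

\section{The proof of Theorem \ref{main}}\label{secmain}

In this section we assume Theorem \ref{finite}. We work in the
$\infty$-category of $K(n)$-local spectra, with unit $\one$, so tensor
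products, sums and colimits are $K(n)$-localized. From now on $E=E_n$ and
$\m=(p,u_1,\dots,u_{n-1})$. We identify $S_n$ with the units of the maximal
order in the central division algebra $D$ over $\Q_p$ of invariant $1/n$, and
we let $P$ be its Sylow pro-$p$ subgroup.

Let $I$ be the fiber of $\one\to E$. The \emph{exponent} $\ell(M)$ of an
object $M$ is the least $N$ such that $I^{\otimes N}\otimes M\to M$ is null.
We use the following properties, for which see \cite[Section 2]{MEx}.
\begin{itemize}
\item An $E$-module has exponent at most $1$. The exponent is subadditive in
cofiber sequences, the exponent of a finite sum is the maximum of the
exponents, and retracts and tensoring with an object do not increase it. Thus
$\ell(M)\leq\ell(R)$ whenever $M$ is a module over a ring $R$.
\item $\Tot_{N-1}(X)$ is the cofiber of $I^{\otimes N}\otimes X\to
L_{K(n)}(X)$. Thus $e(n,p)=\ell(\one)$.
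\item If $\ell(M)\leq N$, any $N$ consecutive maps in the Adams tower of $M$
compose to zero. Thus its Adams spectral sequence has a strong vanishing line
at $N$.
\end{itemize}
Our task is therefore to show that $\ell(\one)\leq N(n,p)$.

We recall the Galois theory of $E$ from \cite{DH}, \cite[Section 5.4]{Rog} and
\cite[Section 10]{MGal}. Let $H\subset G_n$ be closed, and write $\otimes_H$
for the tensor product over $E^{hH}$. There is a contravariant functor
$Y\mapsto E_H(Y)$ from profinite $H$-sets to commutative $E^{hH}$-algebras
with $E_H(H/H')=E^{hH'}$. It takes finite disjoint unions to products, finite
products to tensor products, and cofiltered limits to colimits. We have
\[\pi_*(E\otimes_HE_H(Y))=\Map^c(Y,\pi_*E),\]
and the functor $E\otimes_H(-)$ is conservative. Moreover, $E^{hS_n}$ is
obtained from $\one$ by adjoining the $(p^n-1)$st roots of unity. Hence
$\pi_0E^{hP}\to\F$ is onto, and $\one$ is a retract of $E^{hS_n}$. Since
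$[S_n:P]$ is prime to $p$, it follows that $\one$ is a retract of $E^{hP}$.

Now let $H\subset P$ be closed and let $Z\subset H$ be a finite normal
subgroup. Put $Q=H/Z$, $\delta=\dim Q$ and $R=E^{hZ}=E_H(Q)$. For an
$E^{hH}$-module $M$, let
\[V(M)=\pi_0(E\otimes_HM)/\m,\]
a representation of $H$ over $\F$. Call $M$ \emph{admissible} if
$R\otimes_HM$ is a sum of copies of $R$ and $H$ acts on $V(M)$ with open
stabilizers. In that case $Z$ acts trivially on $V(M)$. Admissible modules
are closed under $\otimes_H$, and $V$ preserves their tensor products.

Let $Y=\lim_iY_i$ be a nonempty profinite $Q$-set, where the $Y_i$ form a
tower of surjections of finite sets. The $Q$-set $Q\times Y$ is isomorphic
over $Q$ to the one with trivial action on $Y$. Therefore
$R\otimes_HE_H(Y)\simeq\colim_i\prod_{Y_i}R$, and this is a sum of copies of
$R$ of which the unit is one. So $E_H(Y)$ and the cofiber $\overline{E}_H(Y)$
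of its unit map are admissible, and $V$ takes the values $\Map^c(Y,\F)$ and
$\Map^c(Y,\F)/\F$ on them.

\begin{Lem}\label{key}
If $M$ is admissible and $H^i_c(Q;V(M))=0$ for all large $i$, then
$\ell(M)\leq(\delta+1)\,\ell(R)$.
\end{Lem}

\begin{proof}
Write $V=V(M)$. We first check that $H^i_c(Q;V)=0$ for $i>\delta$. Suppose
that $i_0$ is the largest degree in which the cohomology is nonzero. Finite
$\F_p[Q]$-modules are iterated extensions of trivial ones, so
$H^{i_0}_c(Q;V\otimes-)$ is right exact on them. By Shapiro's lemma,
$H^{i_0}_c(U;V)$ surjects onto $H^{i_0}_c(Q;V)$ for every open subgroup $U$.
By Lazard's theorem some $U$ has cohomological dimension $\delta$, so
$i_0\leq\delta$.

Let $M_j=\overline{E}_H(Q)^{\otimes_Hj}\otimes_HM$ and $V_j=V(M_j)$. The
cofiber sequences
\begin{equation}\label{adams}\zig
M_j\to R\otimes_HM_j\to M_{j+1}
\end{equation}
induce short exact sequences $0\to V_j\to\Map^c(Q,\F)\otimes V_j\to
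V_{j+1}\to0$ with coinduced middle terms. Hence
$H^1_c(Q;V_\delta)=H^{\delta+1}_c(Q;V)=0$.

Choose a linear retraction $\lambda\colon V_\delta\to W$ onto the invariants
$W=V_\delta^Q$. The adjoint equivariant map
$\lambda'\colon V_\delta\to\Map^c(Q,W)$ is an isomorphism on invariants. A
nonzero discrete representation of a pro-$p$ group over $\F$ has nonzero
invariants, so $\lambda'$ is injective. The invariants of its cokernel embed
in $H^1_c(Q;V_\delta)=0$, so $\lambda'$ is an isomorphism.

Let $R_W$ be a sum of copies of $R$ indexed by a basis of $W$. Since
$R\otimes_HM_\delta$ is a sum of copies of $R$ and $\pi_0R\to\F$ is onto,
$\lambda$ lifts to an $R$-linear map $R\otimes_HM_\delta\to R_W$. Let
$g\colon M_\delta\to R_W$ be its adjoint. Then
$V(g)\colon V_\delta\to\Map^c(Q,W)$ is equivariant, and its composite with
evaluation at $1$ is $\lambda$. So $V(g)=\lambda'$. Thus $E\otimes_Hg$ is a
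map between sums of copies of $E$ that is an isomorphism modulo $\m$. It is
therefore an equivalence, and so is $g$.

We conclude that $M_\delta$ and the $\delta$ middle terms of (\ref{adams})
with $j<\delta$ are all $R$-modules. Subadditivity gives the result.
\end{proof}

The hypothesis of the lemma will come from Scheiderer's profinite version of
Brown's theorem \cite{Sch}. It says that, for a profinite group $Q$ of finite
virtual cohomological dimension, $H^*_c(Q;\F)$ agrees in large degrees with
the equivariant cohomology of the nerve of the poset of nontrivial elementary
abelian $p$-subgroups. Suppose that $Q$ has $p$-rank at most two. Let
$\mathcal A_j$ be the set of such subgroups of rank $j$, and let $\mathcal E$
be the set of inclusions of a member of $\mathcal A_1$ in a member of
$\mathcal A_2$. The theorem then says that the complex
\begin{equation}\label{brown}\zig
\F\to\Map^c(\mathcal A_1\sqcup\mathcal A_2,\F)\to\Map^c(\mathcal E,\F)
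\end{equation}
has vanishing $Q$-hypercohomology in large degrees. A $p$-adic analytic
pro-$p$ group has finitely many conjugacy classes of finite subgroups
\cite[Chapter 4]{DDMS}. So in our situation $\mathcal A_1$, $\mathcal A_2$ and
$\mathcal E$ are finite unions of orbits.

Every finite subgroup of $P$ is cyclic of order $p^j$ with $0\leq j\leq m$,
except that the quaternion group $Q_8$ also occurs when $p=2$ and
$n\equiv2\pmod4$ \cite{Hew}. For a finite subgroup $Z\subset P$, let $H_Z$ be
its normalizer in $P$, and let $\ell_Z=\ell(E^{hH_Z})$. The centralizer of $Z$
has finite index in $H_Z$, so the double centralizer theorem gives
\[\dim H_Z=n^2/\dim_{\Q_p}\Q_p[Z],\]
where $\Q_p[Z]$ is the subalgebra of $D$ generated by $Z$. By Theorem
\ref{finite}, $\ell(E^{hZ})\leq c|Z|/p+1$ for $Z\neq1$. Hence, when $H=H_Z$,
the bound $(\delta+1)\ell(R)$ of Lemma \ref{key} is at most
\[b(Z)=\begin{cases}n^2+1&Z=1,\\ N_j&Z\cong C_{p^j},\ j\geq1,\\
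N'&Z\cong Q_8.\end{cases}\]

Suppose first that $Q=H_Z/Z$ has $p$-rank at most one. We claim that
\begin{equation}\label{rec}\zig
\ell_Z\leq b(Z)+\max_A\ell_A,
\end{equation}
where $A$ ranges over the subgroups of $P$ that contain $Z$ with index $p$,
and an empty maximum is $0$. Take $H=H_Z$. If $\mathcal A_1$ is empty, then
(\ref{brown}) shows that Lemma \ref{key} applies to $E^{hH}$. Otherwise it
applies to $\overline{E}_H(\mathcal A_1)$. The ring $E_H(\mathcal A_1)$ is a
finite product of rings $E^{h(H\cap H_A)}$, and each of these is a module over
the corresponding $E^{hH_A}$. So (\ref{rec}) follows from the cofiber sequence
\[E^{hH}\to E_H(\mathcal A_1)\to\overline{E}_H(\mathcal A_1).\]
If all finite subgroups of $P$ are cyclic, then (\ref{rec}) holds for every
$Z$, and
\[\ell(\one)\leq\ell(E^{hP})\leq n^2+1+N_1+\dots+N_m.\]

Now let $p=2$ and $n\equiv2\pmod4$, so that $m=2$. Inequality (\ref{rec})
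still holds unless $Z=\{\pm1\}$. It gives $\ell_A\leq N'$ for $A\cong Q_8$ and
$\ell_A\leq N_2+N'$ for $A\cong C_4$. Take $Z=\{\pm1\}$ and $H=P$. The sets
$\mathcal A_1$ and $\mathcal A_2$ correspond to the copies of $C_4$ and $Q_8$
in $P$. As above, we obtain
\[\ell(E_H(\mathcal A_1\sqcup\mathcal A_2))\leq N_2+N',\qquad
\ell(E_H(\mathcal E))\leq N'.\]

Let $M'=\overline{E}_H(\mathcal A_1\sqcup\mathcal A_2)$. The difference of the
two projections from $\mathcal E$ induces a map $M'\to E_H(\mathcal E)$.
Together with the unit of $R$, it defines a cofiber sequence
\[M'\to E_H(\mathcal E)\oplus(R\otimes_HM')\to M.\]
After tensoring with $R$, the second component of the first map is split
injective, with cofiber $R\otimes_H\overline{E}_H(Q)\otimes_HM'$. Therefore
$M$ is admissible, and there is an exact sequence
\[0\to V(M')\to\Map^c(\mathcal E,\F)\oplus
\bigl(\Map^c(Q,\F)\otimes V(M')\bigr)\to V(M)\to0.\]
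By (\ref{brown}), Lemma \ref{key} applies to $M$ and gives $\ell(M)\leq N_1$.
Since $\ell(R)\leq c+1\leq N'$, we get $\ell(M')\leq N_1+N'$. Hence
\[\ell_{\{\pm1\}}\leq N_1+N_2+2N'.\]
Applying (\ref{rec}) to the trivial subgroup gives $\ell(\one)\leq N(n,p)$.

It remains to verify the numerical estimate. For $j\leq m$ we have
$p^j\leq pn/(p-1)$. This gives $N_j\leq3n(n+1)q$ for odd $p$, and
$N_j\leq(2n^2+2^j)q\leq2n(n+1)q$ for $p=2$, which suffices when $N'=0$. When
$N'\neq0$, we have $n\geq2$ and
\[N(n,2)\leq n^2+1+(8n^2+22)q\leq12n(n+1)q.\]
This completes the proof of Theorem \ref{main}.

\section{The proof of Theorem \ref{finite}}\label{secfinite}

From here on, group actions are Borel actions and tensor products are not
localized. Let $C=\langle\zeta\rangle\subset S_n$ have order $p$, and put
$d=q-1$. The element $\zeta-1\in D$ has valuation $1/(p-1)=k/n$. So, as an
automorphism of the Honda formal group, $\zeta$ has the form
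\begin{equation}\label{zeta}\zig
\zeta(x)=x+ax^q+\cdots,\qquad a\in\F^\times,
\end{equation}
and the same is true of $\zeta^{-1}$.

For $p=2$ we use the following theorem of Hahn and Shi
\cite[Theorem 1.2]{HS}. The $RO(C)$-graded homotopy fixed point spectral
sequence of $E$ has
\[E_2=W(\F)[[\bar u_1,\dots,\bar u_{n-1}]][\bar u^{\pm1}]
[u_{2\sigma}^{\pm1},a_\sigma]/(2a_\sigma).\]
Here $|\bar u|=1+\sigma$, $|u_{2\sigma}|=2-2\sigma$ and $|a_\sigma|=-\sigma$.
The classes $\bar u_i$, $\bar u^{\pm1}$ and $a_\sigma$ are permanent cycles,
and the differentials are generated by
\begin{equation}\label{hs}\zig
d_{2^{i+1}-1}\bigl(u_{2\sigma}^{2^{i-1}}\bigr)
=\bar u_i\,\bar u^{2^i-1}a_\sigma^{2^{i+1}-1},\qquad1\leq i\leq n,
\end{equation}
where $\bar u_n=1$.

\begin{Lem}\label{split}
There is a finite free $C$-CW complex $T$ of dimension at most $c$ such that
the augmentation $E\otimes T_+\to E$ has a $C$-equivariant $E$-linear section.
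\end{Lem}

\begin{proof}
Suppose that $p=2$. By (\ref{hs}), the $E_\infty$-page vanishes in filtrations
at least $2q-1$. So the Euler class $a_\sigma^{2q-1}$ is zero in the homotopy
fixed points, and we can take $T$ to be the unit sphere of $(2q-1)\sigma$.

Now let $p$ be odd. Let $B=\tau_{\geq0}E$, an $E_\infty$-ring with $C$-action.
Tensor products are coproducts of $E_\infty$-rings. So there is a counit map
\[\mu=(1,\zeta,\dots,\zeta^{p-1})\colon B^{\otimes p}\to B,\]
which is equivariant for the permutation action on the source and the given
action on the target. Let $\Delta$ be the Tate diagonal. It is a lax symmetric
monoidal natural transformation, and on suspension spectra it is induced by
the diagonal of spaces \cite[Sections III.1 and III.3]{NS}. We obtain a ring
map
\[\varphi\colon B\xrightarrow{\ \Delta\ }(B^{\otimes p})^{tC}
\xrightarrow{\ \mu^{tC}\ }B^{tC}.\]

Since $C$ is abelian, $\zeta$ is a $C$-equivariant automorphism of $B$.
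Naturality of $\Delta$ and $\mu$ gives
$\varphi\circ\zeta\simeq\zeta^{tC}\circ\varphi$. The map $\zeta^{tC}$ is
homotopic to the identity, because the residual action on $B^{tC}$ is an
action of $C/C$. Thus
\begin{equation}\label{inv}\zig
\varphi\circ\zeta\simeq\varphi.
\end{equation}

The complex orientation of $E$ lifts to an orientation
$x\in\widetilde B^2(\mathbb{CP}^\infty)$. Write
$\zeta_*x=\sum_{j\geq1}y_jx^j$ with $y_j\in\pi_{2j-2}B$. By (\ref{inv}),
\[\varphi(x)=\sum_{j\geq1}\varphi(y_j)\,\varphi(x)^j.\]
But $\varphi(x)$ is a complex orientation of $B^{tC}$, so $\varphi(y_j)=0$ for
all $j\geq2$. Let $y=y_q\in\pi_{2d}B$. Then $\varphi(y)=0$, while
(\ref{zeta}) shows that $y$ is a unit in $\pi_*E$.

Let $\rho$ be the complex regular representation of $C$, and consider the
equivariant map
\[\nu=\mu\circ y^{\otimes p}\colon S^{d\rho}=(S^{2d})^{\otimes p}\to B.\]
Its underlying class is $\prod_i\zeta^iy$, which is a unit in $\pi_*E$. We
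regard $\nu$ as an element of $\pi_0(B\otimes S^{-d\rho})^{hC}$. The diagonal
$S^{2d}\to S^{d\rho}$ has a finite free cofiber, so it induces an equivalence
\[(B\otimes S^{-d\rho})^{tC}\simeq\Sigma^{-2d}B^{tC}.\]
By naturality of $\Delta$, this equivalence carries the image of $\nu$ to
$\varphi(y)=0$. So $\nu$ comes, under the norm map, from
$\pi_0(B\otimes S^{-d\rho})_{hC}$.

The spectrum $B\otimes S^{-d\rho}$ has no homotopy below degree $-2pd=-c$.
Hence every class in $\pi_0$ of its homotopy orbits comes from
$(B\otimes S^{-d\rho}\otimes T_+)_{hC}$, where $T$ is the $c$-skeleton of a
finite type model of $EC$. The norm map for this last spectrum is an
equivalence, since $T$ is finite and free. Therefore $\nu$ lifts to an
equivariant map $S^{d\rho}\to B\otimes T_+$. Extending scalars gives
equivariant $E$-linear maps
\[E\otimes S^{d\rho}\to E\otimes T_+\to E\]
whose composite is an equivalence. This provides the section.
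\end{proof}

We will need norms of modules. Let $F\subset S_n$ be finite and let
$F'\subset F$ be a subgroup. The symmetric monoidal $\infty$-category of
$E$-modules has an $F$-action. Tensoring over the cosets gives a symmetric
monoidal functor
\[\Nm_{F'}^F\colon\mathrm{Mod}(E)^{hF'}\to\mathrm{Mod}(E)^{hF},\qquad
M\mapsto\bigotimes_{g\in F/F'}g_*M,\]
where the tensor product is over $E$. For an $F'$-space $T$, it takes
$E\otimes T_+$ to $E\otimes\Map_{F'}(F,T)_+$.

Now let $F$ be as in Theorem \ref{finite}. It has a unique subgroup $C$ of
order $p$, which is central. Applying $\Nm_C^F$ to Lemma \ref{split} shows
that $E$ is an $F$-equivariant retract of $E\otimes T'_+$, where
$T'=\Map_C(F,T)$ is a product of $|F|/p$ copies of $T$. The group $C$ permutes
the product cells freely, and every nontrivial subgroup of $F$ contains $C$.
So $T'$ is a finite free $F$-CW complex of dimension at most $c|F|/p$.

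Thus $E^{hF}$ is a retract of $(E\otimes T'_+)^{hF}$. Since
$(E\otimes F_+)^{hF}\simeq E$, the skeleta of $T'$ give the required
filtration, and $\ell(E^{hF})\leq c|F|/p+1$. Finally, by \cite{DH}, the
Devinatz--Hopkins spectrum $E^{hF}$ is the ordinary homotopy fixed point
spectrum, and its $K(n)$-local $E$-Adams spectral sequence is the homotopy
fixed point spectral sequence. This proves Theorem \ref{finite}.

\section{The proof of Theorem \ref{lower}}\label{seclower}

We begin by choosing the classes that will be shown to be nonzero. Let
$C=\langle\zeta\rangle\subset S_n$ have order $p$, and choose an open normal
subgroup $U\subset G_n$ with $U\cap C=1$. Put $j=[G_n/U:C]$. The total Chern
class of the regular representation of $G_n/U$ restricts on $C$ to
$(1-b^{p-1})^j$, where $b$ generates $H^2(C;\Z)$. So its Chern class of index
$(p-1)j$ gives a $p$-power torsion class
$\gamma\in H^{2(p-1)j}_c(G_n;\pi_0E)$ whose image in $H^*(C;\F)$ is not
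nilpotent.

For all large $i$, the Leibniz rule shows that
\[z=\gamma^{p^i}\in E_2^{s,0},\qquad s=2(p-1)jp^i,\]
survives to $E_r$. We will prove that $z$ is not hit by a differential of
length less than $r$. This gives the first assertion of the theorem. The
others follow, since Theorem \ref{main} implies that $z$ is eventually hit
when $s$ is large.

For any subgroup $\Gamma\subset G_n$, regarded as a discrete group, the
inclusion of continuous cochains maps the descent spectral sequence to the
ordinary homotopy fixed point spectral sequence for $\Gamma$. From $E_2$ on,
the latter is the spectral sequence of the Postnikov tower of $E$
\cite[Appendix B]{GM}. It suffices to prove our claim about $z$ for one
$\Gamma$. We write $v_t=u_tu^{1-p^t}$ for $1\leq t<n$.

\subsection*{The prime two}
Here $C=\{\pm1\}$ is central. Let $I_h=(2,u_1,\dots,u_{h-1})$. The following
fact is surely known, but we include a proof.

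\begin{Lem}\label{noinv}
If $w>0$ and $1\leq h\leq n-1$, then $(\pi_{-2w}E/I_h)^{S_n}=0$.
\end{Lem}

\begin{proof}
Suppose that $f$ is a nonzero invariant. The element $v_h$ is an invariant
nonzerodivisor modulo $I_h$. After dividing by a power of it, which only
increases $w$, we may assume that $f$ is not divisible by $v_h$. If $h<n-1$,
we can then reduce modulo $I_{h+1}$ and repeat. So we may assume that $h=n-1$
and that $f$ is a unit.

The element $\xi=v_{n-1}^{\,w}f^{2^{n-1}-1}\in\F[[u_{n-1}]]$ is then invariant
and has positive, finite order. The extension $\F((u_{n-1}))/\F((\xi))$ is
finite, so a subgroup of finite index in $S_n$ acts trivially on
$\F[[u_{n-1}]]$. By Lubin--Tate theory, the elements of this subgroup lift to
automorphisms of the deformation of the Honda group over $\F[[u_{n-1}]]$. They
span $D$ over $\Q_2$, so the endomorphism ring of this deformation has
$\Z_2$-rank at least $n^2$. But its geometric generic fiber has height $n-1$,
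so the rank is at most $(n-1)^2$. This is a contradiction.
\end{proof}

Take $\Gamma=S_n$, and take $i$ large enough that $2^{n+1}$ divides $s$. Set
\[w_0=(2^n-1)+(2^{n-1}-1)-1,\qquad E'=\tau_{[-2w_0,-1]}E,\]
so that $r=2w_0+3$. Suppose that $z$ is hit by a differential of length less
than $r$. All differentials have odd length, so $z$ lies in the image of the
boundary map
\[\pi_{1-s}(E')^{h\Gamma}\to\pi_{-s}(H\pi_0E)^{h\Gamma}=H^s(\Gamma;\pi_0E).\]
Map a preimage of $z$ to $\pi_{1-s}(E')^{tC}$. The resulting element is
$S_n$-invariant. It is nonzero, because its boundary is the nonzero image of
$z$ in $\widehat H^s(C;\pi_0E)$. We will show that $\pi_{1-s}(E')^{tC}$ has no
nonzero invariants.

The Postnikov filtration on this group is finite and $S_n$-stable. For
$1\leq w\leq w_0$, its quotient in internal degree $-2w$ embeds equivariantly
in
\[\widehat H^{s-1-2w}(C;\pi_{-2w}E)/J_w.\]
Here $J_w$ consists of the classes that are hit, in the Tate spectral sequence
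of $E$, by differentials originating in internal degrees at least $-2w_0$. The
Tate cohomology group vanishes for even $w$. For odd $w$ it is
$\pi_{-2w}E/2$, with generator
\[\bar u^{-w}\,u_{2\sigma}^{\,l}\,a_\sigma^{s-1-2w},\qquad l=(w+1-s)/2.\]
Since $l\equiv(w+1)/2\pmod{2^n}$ and $0<(w+1)/2<2^n$, the integer $l$ is an
odd multiple of $2^{g-1}$ for some $1\leq g\leq n$.

The Tate spectral sequence is obtained by inverting $a_\sigma$, so we can read
off $J_w$ from (\ref{hs}). For $1\leq h\leq g$, the classes in this bidegree
that are hit by differentials of length at most $2^h-1$ are the multiples of
$I_h$. No further classes are hit, since $d_{2^{g+1}-1}$ is injective on the
quotient by $I_g$. Thus $J_w$ consists of the multiples of $I_h$ for some
$1\leq h\leq g$.

If $h=n$, then $g=n$, and hence $w=2^n-1$. The differential of length $2^n-1$
into this bidegree then originates in internal degree
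\[-2w-(2^n-2)=-2(w_0+1),\]
which is out of range. So $h\leq n-1$ in every case. By Lemma \ref{noinv},
none of the filtration quotients has a nonzero invariant. Neither, then, does
$\pi_{1-s}(E')^{tC}$. This contradiction proves the theorem for $p=2$.

\subsection*{Odd primes}
We will map $E$ to an equivariant module with a long gap in its homotopy. Let
$\omega\in W(\F)^\times\subset S_n$ be a root of unity of order $d=q-1$. The
centralizer of $\omega$ in $D$ is a central division algebra of index $p-1$
over $\Q_p(\omega)$, so it contains a primitive $p$th root of unity. We may
therefore choose $\zeta$ to commute with $\omega$. Let
$\Gamma=C\times\langle\omega\rangle$.

The element $\omega$ acts $W(\F)$-linearly on $\pi_*E$, fixes each $v_t$, and
multiplies $u$ by a primitive $d$th root of unity. Let $\mathfrak a$ be the
ideal generated by the $(p-1)(k-1)$ elements $u_t$ with $k\nmid t$. Since $d$
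divides $p^t-1$ when $k\mid t$, the element $\omega$ acts trivially on
$\pi_0E/\mathfrak a$. So the $\omega$-invariants of $\pi_*E/\mathfrak a$ lie
in degrees divisible by $2d$.

For $1\leq i<k$, put $i'=i+(p-2)k$ and
\[x_i=v_{i'}\,u^{p^{i'}-p^i}\in\pi_{2(p^i-1)}E.\]
This element is $\omega$-invariant, because $d$ divides $p^{i'}-p^i$.

\begin{Lem}\label{regular}
The elements $\zeta^jx_i$, for $1\leq i<k$ and $0\leq j\leq p-2$, form a
regular sequence that generates $\mathfrak a\cdot\pi_*E$.
\end{Lem}

\begin{proof}
These elements are $\omega$-invariant and their degrees are not divisible by
$2d$, so they lie in $\mathfrak a\cdot\pi_*E$. In $BP_*BP$ we have
\[\eta_R(v_h)\equiv\sum_{a=1}^hv_a\,t_{h-a}^{\,p^a}
\pmod{(p)+(v_1,\dots,v_h)^2};\]
see \cite[Section 4.3]{Rav86}. Evaluate this at $\zeta$. By (\ref{zeta}), the
value of $t_a$ lies in $\m$ for $0<a<k$ and is a unit for $a=k$. So for
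$k<h<n$, modulo $(p)+\m^2$, the element $(\zeta-1)v_h$ is a unit multiple of
$v_{h-k}$ plus a combination of the $v_a$ with $a<h-k$.

Since $\zeta u\equiv u\pmod\m$, it follows that $(\zeta-1)^jx_i$ has leading
term a unit multiple of $v_{i'-jk}$. The indices $i'-jk$ run once through the
integers in $[1,n-1]$ that are not divisible by $k$. Hence our elements are
linearly independent modulo $(p)+\m^2$, and so, up to powers of $u$, they are
part of a regular system of parameters. They are as numerous as the generators
of $\mathfrak a$, so they generate it by Nakayama's lemma.
\end{proof}

The order of $\omega$ is prime to $p$, so $x_i$ lifts to
$\pi_*E^{h\langle\omega\rangle}$. Thus the cofiber $E/x_i$ is an
$\langle\omega\rangle$-equivariant $E$-module under $E$. Define
\[Y=\bigotimes_{i=1}^{k-1}\Nm_{\langle\omega\rangle}^{\Gamma}(E/x_i),\]
where the tensor product is over $E$, and $Y=E$ if $k=1$. There is a
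$\Gamma$-equivariant map $E\to Y$.

As an $\langle\omega\rangle$-equivariant module, $Y$ is the tensor product of
the $E/\zeta^jx_i$ for $1\leq i<k$ and $0\leq j\leq p-1$. By Lemma
\ref{regular}, the product $Y'$ of the factors with $j\leq p-2$ has homotopy
$\pi_*E/\mathfrak a$. The remaining factors give $Y$ an
$\langle\omega\rangle$-equivariant filtration with bottom layer $Y'$, whose
layers are
\[\Sigma^{\sum_{i\in A}(2p^i-1)}\,Y',\qquad A\subset\{1,\dots,k-1\}.\]

Put $L=\sum_{i=1}^{k-1}(2p^i-1)$, so that $L\leq q-p$ and $r=2d-L+1>q$. For
nonempty $A$, the suspension degree lies between $2p-1$ and $L$. The
$\omega$-invariant homotopy of $Y'$ lies in degrees divisible by $2d$.
Consequently
\[(\pi_0Y)^{\omega}=\pi_0E/\mathfrak a,\qquad
(\pi_tY)^{\omega}=0\quad\text{for }L-2d<t<0.\]

The homotopy fixed point spectral sequence of $Y^{h\Gamma}$ has
$E_2^{*,t}=H^*(C;(\pi_tY)^\omega)$. The image of $z$ in
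$H^s(C;\pi_0E/\mathfrak a)$ is nonzero, since its further image in $H^s(C;\F)$
is nonzero. A differential of length $r'$ into this group originates in
internal degree $1-r'$, so its source vanishes unless $r'\geq2d-L+1=r$.
Therefore $z$ is not hit by a differential of length less than $r$, and
Theorem \ref{lower} is proved.

\begin{thebibliography}{99}

\bibitem{BLLLSZ} I. Bobkova, A. Lachmann, A. Li, A. Lima, V. Stojanoska and
A. Y. Zhang, \emph{Bounding the $K(p-1)$-local exotic Picard group at $p>3$},
arXiv:2403.15572.

\bibitem{Car} C. Carrick, \emph{Chromatic defect, Wood's theorem and higher
real $K$-theories}, Geom. Topol. 30 (2026), 1051--1108.

\bibitem{DT} D. G. Davis and T. Torii, \emph{Every $K(n)$-local spectrum is
the homotopy fixed points of its Morava module}, Proc. Amer. Math. Soc. 140
(2012), 1097--1103.

\bibitem{DH} E. S. Devinatz and M. J. Hopkins, \emph{Homotopy fixed point
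spectra for closed subgroups of the Morava stabilizer groups}, Topology 43
(2004), 1--47.

\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal,
\emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press,
1999.

\bibitem{DLS} Z. Duan, G. Li and X. D. Shi, \emph{Vanishing lines in chromatic
homotopy theory}, Geom. Topol. 29 (2025), 903--930; arXiv:2204.08600.

\bibitem{GHMR} P. Goerss, H.-W. Henn, M. Mahowald and C. Rezk, \emph{On
Hopkins' Picard groups for the prime $3$ and chromatic level $2$}, J. Topol. 8
(2015), 267--294.

\bibitem{GM} J. P. C. Greenlees and J. P. May, \emph{Generalized Tate
cohomology}, Mem. Amer. Math. Soc. 113 (1995), no. 543.

\bibitem{HS} J. Hahn and X. D. Shi, \emph{Real orientations of Lubin--Tate
spectra}, Invent. Math. 221 (2020), 731--776; arXiv:1707.03413.

\bibitem{Henn} H.-W. Henn, \emph{On finite resolutions of $K(n)$-local
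spheres}, in Elliptic cohomology, London Math. Soc. Lecture Note Ser. 342,
2007, 122--169.

\bibitem{Hew} T. Hewett, \emph{Finite subgroups of division algebras over
local fields}, J. Algebra 173 (1995), 518--548.

\bibitem{HHR} M. A. Hill, M. J. Hopkins and D. C. Ravenel, \emph{On the
nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016),
1--262.

\bibitem{MGal} A. Mathew, \emph{The Galois group of a stable homotopy theory},
Adv. Math. 291 (2016), 403--541.

\bibitem{MEx} A. Mathew, \emph{Examples of descent up to nilpotence},
arXiv:1701.01528.

\bibitem{Mor} I. Mor, \emph{Picard and Brauer groups of $K(n)$-local spectra
via profinite Galois descent}, arXiv:2306.05393.

\bibitem{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic
homology}, Acta Math. 221 (2018), 203--409.

\bibitem{Rav86} D. C. Ravenel, \emph{Complex cobordism and stable homotopy
groups of spheres}, Academic Press, 1986.

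\bibitem{Rav92} D. C. Ravenel, \emph{Nilpotence and periodicity in stable
homotopy theory}, Ann. of Math. Stud. 128, Princeton University Press, 1992.

\bibitem{Rog} J. Rognes, \emph{Galois extensions of structured ring spectra},
Mem. Amer. Math. Soc. 192 (2008), no. 898.

\bibitem{Sch} C. Scheiderer, \emph{Farrell cohomology and Brown theorems for
profinite groups}, Manuscripta Math. 91 (1996), 247--281.

\end{thebibliography}

\end{document}
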